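# Full-dimensional KAM tori with polynomial decay for the NLS without external parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the analytic nonlinear Schrödinger equation on the circle with a nonzero cubic term. For every sufficiently large $p$, we prove that most small linear tori with amplitudes of order $\varepsilon\langle j\rangle^{-p}$, $j\in\mathbb Z$, persist. All Fourier modes are excited, the frequencies are rationally independent, and the solutions have only finite Sobolev regularity. No external parameter is used.

## 1. Introduction

Consider, for $x\in\mathbb R/2\pi\mathbb Z$,
$$
\mathrm i\,\partial_tu=-\partial_x^2u+V*u+f(|u|^2)u. \tag{1}
$$
Here $u=\sum u_je^{\mathrm ijx}$, $(V*u)_j=V_ju_j$ with $V_j\in\mathbb R$, and $f$ is real analytic near $0$ with $f(0)=0$. Put $\langle j\rangle=\max(1,|j|)$, and let $E_p$ be the space with norm $\sup_j\langle j\rangle^p|u_j|$. The linear equation preserves the tori
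$$T_I=\{u:\ |u_j|^2=I_j\ \text{ for all }j\},$$
which we give the product topology. Kuksin [12, Problem 7.1] asked whether full-dimensional tori with $I_j$ of order a negative power of $|j|$ can survive a nonlinear perturbation.

### Known results

*With $V$ used as an infinite set of parameters.* Bourgain [8] constructed full-dimensional tori with $I_j\asymp e^{-c\sqrt{|j|}}$. Larger Gevrey families were obtained in [6, 4]. The slowest decay known for full-dimensional tori is $I_j\asymp e^{-c(\log|j|)^\beta}$ with $\beta>2$, due to Cong [9]. Biasco, Massetti and Procesi reached polynomial decay, in $E_p$ with $p>1$, for actions supported on the powers of two [5] and on other sparse sets [7].

*Without parameters* ($V=0$, $f'(0)\ne0$). Kuksin and Pöschel [13] constructed finite-dimensional tori. Bernier, Grébert and Robert [2] constructed infinite-dimensional tori with lacunary support. Bernier and Procesi [3] allow full support, with super-exponentially decaying actions. They point out that two-sided bounds $|u_j|\asymp\sqrt{I_j}$ are known only for equations with random potentials.

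*In the negative direction.* For the quintic equation with a specially constructed Diophantine $V$, Tong and Li [14] showed that a fixed relative neighbourhood of a polynomially decaying torus contains no invariant torus.

### The new result

**Theorem.** There is an absolute constant $p_0$ with the following property. Let $p\ge p_0$, $f'(0)\ne0$ and $\sup_j|V_j|<1/2$; in particular, $V=0$ is allowed. Let $0<\varepsilon<\varepsilon_0(p,f,V)$, and let $(a_j)$ be any sequence with
$$0\le a_j\le\varepsilon\langle j\rangle^{-p}.$$
Choose the $I_j$ independently and uniformly in $[a_j^2/2,a_j^2]$. With probability at least $1-2\varepsilon^{1/10000}$, there are $\omega\in\mathbb R^{\mathbb Z}$ and an injective map $\Psi:T_I\to E_p$, continuous into $E_{p'}$ for every $p'<p$, such that:

1. for every $v\in T_I$, the function $u(t)=\Psi\big((e^{-\mathrm i\omega_jt}v_j)_j\big)$ is a global solution of (1);
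2. $\|\Psi(v)-v\|_{E_p}\le\varepsilon^{4/3}$ for all $v\in T_I$, and $|\omega_j-j^2-V_j|\le\varepsilon$ for all $j$;
3. the frequencies $\omega_j$ with $a_j>0$ are linearly independent over $\mathbb Q$.

Taking $a_j=\varepsilon\langle j\rangle^{-p}$ gives the following.

**Corollary.** Under these assumptions, (1) has invariant tori homeomorphic to $\mathbb T^{\mathbb Z}$ on which every solution is almost periodic, has dense orbit, and satisfies
$$\tfrac12\varepsilon\langle j\rangle^{-p}\le|u_j(t)|\le2\varepsilon\langle j\rangle^{-p}\qquad(j\in\mathbb Z,\ t\in\mathbb R).$$
In particular, $u(t)$ lies in the Sobolev space $H^{p'}$ exactly when $p'<p-\frac12$.

This answers Kuksin's question affirmatively for (1), for all large exponents. It removes both the sparseness and the external parameters from [5, 7]. Compared with [3], it gives polynomial decay, two-sided bounds, and a set of actions of large product measure.

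The constant $p_0$ is large and we do not optimize it. We do not treat the small values of $p$ that [5, 7] allow on sparse sets, nor the case $f'(0)=0$.

### Method

We impose no Diophantine condition. Instead, we measure the perturbation by an $\ell^s$ sum over its Fourier components, with $s$ small, and reveal the binary digits of the actions step by step. The current perturbation depends only on the digits already revealed. The next digits make each component resonant with a small probability $\pi$. The resonant part is therefore smaller than the whole by a factor of about $\pi^{1/s}$, and can be left in the remainder. This costs no decay in $j$.

Several ingredients have precedents.

- Fractional moments come from localization theory [1]. They are also used, for one normal form step, in [14].
- Eliminating only the currently nonresonant terms is as in renormalization approaches to KAM theory [11].
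- Using $|u_j|^2-\xi_j$ alongside Cartesian variables follows [8], and the quartic normal form is that of [13].
- Uniform control of the action-to-frequency map, modulo the mass, is central in [2, 3]. We obtain it from a norm related to the Töplitz–Lipschitz property of [10].

The proof below is self-contained.

## 2. Symbols and norms

### 2.1. Scales

Let $\tau>0$ be a small absolute constant, and put
$$s=1/600,\qquad\sigma=1/(100\tau),\qquad p_0=2/\tau,\qquad g=f'(0),\qquad\lambda_j=j^2+V_j.$$
To a *scale* $0<r\le\varepsilon$ we attach
$$q=r^{1/5000},\quad N=r^{-\tau},\quad\gamma=\frac1{|\log r|},\quad\phi_j=\min\{1,(N/|j|)^\sigma\},\quad w_j=4a_j+r\phi_j .$$
Since $p\ge p_0>\sigma$,
$$\sum_j\phi_j\le CN,\qquad\text{and}\qquad a_j\le r^2\phi_j,\quad w_j\le2r\phi_j\quad\text{for }|j|>N. \tag{2}$$

Constants $C$ depend only on $\tau,p,f,V$. We write
$$X\lesssim Y\quad\text{if}\quad X\le CN^{C'}Y,$$
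where $C'$ is a numerical exponent **independent of $\tau$**. Only finitely many such exponents occur. We fix $\tau\le10^{-3}$ so that $C'\tau\le10^{-5}$ for all of them, and then take $\varepsilon_0$ small. Thus $X\lesssim Y$ implies $X\le q^{-1/10}Y$. Note that $1/\gamma\lesssim1$. The factor $N^\sigma=r^{-1/100}$ is never hidden in this notation.

### 2.2. Symbols

For $k=(j,\pm)\in\mathbb Z\times\{+,-\}$, put $\bar k=(j,\mp)$, $|k|=|j|$, $w_k=w_j$ and $\phi_k=\phi_j$. Write $\zeta_{(j,+)}=u_j$, $\zeta_{(j,-)}=\bar u_j$ and $\partial_k=\partial/\partial\zeta_k$.

A *symbol* is a power series $F=\sum F_{m\alpha}J^m\zeta^\alpha$ in the independent variables $J=(J_j)_{|j|\le N}$ and $\zeta$. We require that for each of its monomials the vector $\nu_j=\alpha_{(j,+)}-\alpha_{(j,-)}$ satisfies the conservation laws
$$\sum_j\nu_j=0,\qquad\sum_jj\nu_j=0. \tag{3}$$
The part of $F$ with $\nu=0$ is denoted by $F^{\rm int}$. A symbol is *real* if exchanging $u$ and $\bar u$ conjugates its coefficients.

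A *centre* is a sequence $\xi$ with $0\le\xi_j\le a_j^2$, and $\xi_j=0$ for $|j|>N$. Given a centre, a symbol *represents* the function of $u$ obtained by setting $J_j=|u_j|^2-\xi_j$. Different symbols may represent the same function.

Hamilton's equations are $\dot u_j=-\mathrm i\,\partial H/\partial\bar u_j$. By the chain rule, the Poisson bracket of represented functions is represented by
$$
\mathrm i\{F,G\}=(F,G)+\sum_{|j|\le N}\big(\Theta_jF\,\partial_{J_j}G-\partial_{J_j}F\,\Theta_jG\big), \tag{4}
$$
where $\Theta_j$ multiplies each monomial by $\nu_j$, and
$$(F,G)=\sum_j\big(\partial_{u_j}F\,\partial_{\bar u_j}G-\partial_{\bar u_j}F\,\partial_{u_j}G\big).$$
In particular, $\{\sum\omega_j|u_j|^2,G\}=L_\omega G$, where $L_\omega$ multiplies each monomial by $\mathrm i\,\omega\cdot\nu$.

### 2.3. Quadratic forms

Fix $d\ge2$, a monomial $J^m\zeta^\beta$, and indices $k_3,\dots,k_d$. The coefficient of this monomial in $\partial_{k_1}\cdots\partial_{k_d}F$ is a symmetric matrix in $(k_1,k_2)$. By (3), it has at most one nonzero entry in each row. It is the Hessian of a form of *type $b$*,
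$$\sum_jA(j)\,u_{j+b}\bar u_j ,$$
or of a form of *pair type*,
$$\tfrac12\sum_jA(j)\,u_ju_{b-j}\quad\text{or}\quad\tfrac12\sum_jA(j)\,\bar u_j\bar u_{b-j},\qquad A(j)=A(b-j).$$
We identify the matrix, the form and the sequence $A$. For $e=1,2$, put
$$|A|_{(e)}=|A(\infty)|+\|A-A(\infty)\|_{\ell^e},\qquad A(\infty)=\lim_{|j|\to\infty}A(j),$$
with value $+\infty$ if the limit does not exist. Define a weak norm $|A|$ and a strong norm $|A|^*$ by
$$
\begin{array}{lll}
\text{type }0: & |A|=|A|_{(1)}, & |A|^*=|A|_{(1)};\\
\text{type }b\ne0: & |A|=|A|_{(2)}, & |A|^*=\|A\|_{\ell^2}+\|A(\cdot+b)-A\|_{\ell^1};\\
\text{pair type}: & |A|=\|A\|_{\ell^\infty}, & |A|^*=\|A\|_{\ell^1}.
\end{array}
$$
In all cases, $\|A\|_{\ell^\infty}\le|A|\le|A|^*\le3\|A\|_{\ell^1}$.

### 2.4. Norms of symbols

For a power series $T$ with coefficients in normed spaces, and $0<\vartheta\le2$, put
$$|T|_\vartheta=\sum_{m,\beta}|T_{m\beta}|\,(\vartheta r^2)^{|m|}(\vartheta w)^\beta .$$
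We omit $\vartheta$ when it is fixed. Comparing monomials gives the Cauchy estimate
$$\sum_kw_k|\partial_kT|_\vartheta+r^2\sum_j|\partial_{J_j}T|_\vartheta\le\frac{|T|_{\vartheta'}}{\vartheta'-\vartheta}\qquad(\vartheta<\vartheta'). \tag{5}$$

Let $D^dF$ be the array-valued series $(\partial_{k_1}\cdots\partial_{k_d}F)_{k_1,\dots,k_d}$. For $d=1$, its coefficients carry the supremum norm. For $d\ge2$, they carry the supremum over $k_3,\dots,k_d$ of the weak norm in $(k_1,k_2)$. Also put $|F|_\nabla=\sup_k\phi_k^{-1}|\partial_kF|$. From the definitions,
$$|D^1F|\le CN|F|_\nabla,\qquad|\partial_kD^dF|\le|D^{d+1}F|,\qquad\sum_{k'}|\partial_{k'}\partial_kF|\le|D^2F|. \tag{6}$$

With $\rho_d=r^d$ for $d\le3$ and $\rho_4=r^{21/4}$, define
$$[F]_\vartheta=|F|+r|F|_\nabla+\sum_{d=2}^4\rho_d\,|D^dF|.$$
For an integer vector $\ell=(\ell_j)_{|j|\le N}$, the *block* $F^\ell$ consists of the monomials with $\nu_j=\ell_j$ for all $|j|\le N$. Our main quasi-norm is
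$$\|F\|_\vartheta=\Big(\sum_\ell[F^\ell]_\vartheta^{\,s}\Big)^{1/s}.$$
It satisfies $[F]\le\|F\|$ and $\|\sum F_n\|^s\le\sum\|F_n\|^s$. Using strong norms in place of weak ones defines $[F]^*$ and $\|F\|^*$. In these four quantities we always take $1\le\vartheta\le2$.

## 3. Basic estimates

**Lemma 1.** For forms as in §2.3, $|(A,A')|\le C|A|\,|A'|^*$.

*Proof.* The bracket is again such a form. Its sequence is a sum of at most two products of shifted or reflected copies of $A$ and $A'$. Hence
$$\|(A,A')\|_{\ell^e}\le C\|A\|_{\ell^\infty}\|A'\|_{\ell^e},\qquad e=1,2.$$
This settles the case where $A'$ has pair type. It also settles the case where $A'$ has type $0$, because the bracket of $A$ with $\sum u_j\bar u_j$ is $0$ or $\pm2A$.

If $A'$ has type $b\ne0$, the $\ell^2$ bound suffices unless $A$ has type $-b$. In that case the bracket has type $0$, with sequence
$$A(j)A'(j-b)-A(j+b)A'(j).$$
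Its $\ell^1$ norm is at most
$$|A(\infty)|\,\|A'(\cdot-b)-A'\|_{\ell^1}+2\|A-A(\infty)\|_{\ell^2}\|A'\|_{\ell^2}.\qquad\square$$

**Lemma 2 (brackets).** If $\vartheta<\vartheta_1$ and $\vartheta<\vartheta_2$, then
$$\|\{F,\chi\}\|_\vartheta\lesssim\frac{\|F\|_{\vartheta_1}\,\|\chi\|^*_{\vartheta_2}}{r^2(\vartheta_1-\vartheta)(\vartheta_2-\vartheta)}.$$

*Proof.* The bracket $\{F^\ell,\chi^{\ell'}\}$ lies in the block $\ell+\ell'$. By subadditivity of $\|\cdot\|^s$, we may assume that $F$ and $\chi$ are single blocks.

First, $[FG]\lesssim[F][G]$ for any symbols. To see this, apply Leibniz' rule and fix a monomial in each factor. If $\partial_{k_1}$ and $\partial_{k_2}$ fall on the same factor, its matrix is multiplied by a scalar. If they fall on different factors, (3) determines both indices, so the resulting symmetric matrix has at most two nonzero entries. Conclude with (6) and $\rho_d\le\rho_i\rho_{d-i}$.

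On the block $\ell$ we have $\Theta_jF=\ell_jF$. Every monomial of $D^dF$, $d\le4$, has degree at least $|\ell_j|-4$. Hence $[\Theta_jF]_\vartheta\le C[F]_{\vartheta_1}/(\vartheta_1-\vartheta)$, and likewise for $\chi$. With (5) and the product estimate, this bounds the sum over $|j|\le N$ in (4).

Now apply $d\le4$ derivatives to $(F,\chi)$. The term in which all of them fall on $F$ is bounded by
$$\sum_k|\partial_kT|\,|\partial_{\bar k}\chi|\le r^{-1}|\chi|_\nabla\sum_kw_k|\partial_kT| .$$
Here $T=D^dF$, or $T=\partial_{k'}F$ when we estimate $|\cdot|_\nabla$. Then (5) applies. The term in which all derivatives fall on $\chi$ is symmetric.

In the remaining terms, $i$ derivatives fall on $F$ and $d-i$ on $\chi$, with $1\le i<d$. Fix $k_3,\dots,k_d$ and a monomial in each factor.

- If $\partial_{k_1},\partial_{k_2}$ fall on the same factor, then the other factor determines the summation index in $(F,\chi)$, by (3). So a single matrix is multiplied by a scalar.
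- The two terms in which $\partial_{k_1},\partial_{k_2}$ fall on different factors add up to the Hessian of a bracket $(A,A')$. Lemma 1 applies to it.

These terms are therefore bounded by $C|D^{i+1}F|\,|D^{d-i+1}\chi|^*$. Finally, $\rho_d\le r^{-2}\rho_{i+1}\rho_{d-i+1}$. $\square$

**Lemma 3 (cutoffs).** Let $L\ge1$. Let $\Pi$ keep or delete each monomial $J^m\zeta^\alpha$ by a rule depending only on $|\alpha|$, on $(\alpha_k)_{|k|\le L}$, and on whether $\nu=0$. Then $[\Pi F]\le CL[F]$ and $\|\Pi F\|\le CL\|F\|$.

*Proof.* Deleting coefficients can increase only the norms of forms of type $b$. Such a sequence $A(j)$ is multiplied by a function of $j$ with values in $\{0,1\}$. This function is constant on the set where $|j|,|j+b|>L$, except possibly at one $j$ where $\nu=0$. Changing $CL$ entries costs at most $CL\|A\|_{\ell^\infty}$. $\square$

**Lemma 4 (division).** Let $\omega$ be real with $|\omega_j-j^2|\le1$, and let $0<\delta\le1$. If $|\omega\cdot\nu|\ge\delta$ for every monomial of $F$, then $\|L_\omega^{-1}F\|^*\le C\delta^{-1}\|F\|$.

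*Proof.* The bounds for $|\cdot|$ and $|\cdot|_\nabla$ are immediate. Each sequence $A(j)$ is divided by $\mathrm i\Omega(j)$, where $|\Omega(j)|\ge\delta$ whenever $A(j)\ne0$. We show that $|A/\Omega|^*\le C\delta^{-1}|A|$.

For type $0$, $\Omega$ is constant.

For pair type, $\Omega(j)$ is within $2$ of $c\pm2(j-b/2)^2$ for some real $c$. Hence $\sum_j\min(\delta^{-1},|\Omega(j)|^{-1})\le C/\delta$, uniformly in $b$ and $c$. Here we use $|x^2-y^2|\ge(|x|-|y|)^2$.

For type $b\ne0$, $\Omega(j)$ is within $2$ of $y(j)=c+2bj$ for some real $c$. Put $\psi(j)=1/y(j)$ if $|y(j)|>4|b|$. Put $\psi(j)=0$ at the other points, of which there are at most five. Away from those points, $|1/\Omega|\le2|\psi|$ and $|1/\Omega-\psi|\le4\psi^2$. Since $\|\psi\|_{\ell^2}\le C$, the Cauchy–Schwarz inequality gives
$$\|A/\Omega-A(\infty)\psi\|_{\ell^1}\le C\delta^{-1}|A|.$$
The total variation of $\psi$ is at most $1/|b|$. So $\|\psi(\cdot+b)-\psi\|_{\ell^1}\le1$, and $|\psi|^*\le C$. $\square$

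Given a scale and a centre, define open subsets of $E_\sigma$, and norms on tangent vectors $z$ at $u$, by
$$\mathcal D(\varrho)=\Big\{u:\ \sup_j\frac{|u_j|}{w_j}<\varrho,\ \ \max_{|j|\le N}\frac{\big||u_j|^2-\xi_j\big|}{r^2}<\varrho\Big\},$$
$$|z|_u=\max\Big\{\sup_j\frac{|z_j|}{w_j},\ \max_{|j|\le N}\frac{|2\operatorname{Re}(\bar u_jz_j)|}{r^2}\Big\}.$$

**Lemma 5 (flows).** Let $F$ be real, with $\theta=r^{-2}[F]_1<\infty$. Its Hamiltonian vector field $X_F$ is smooth on $\mathcal D(1/2)$, and $|X_F(u)|_u\le C\theta$.

If $\theta\le r^{1/2}$, $\varrho\le2/5$ and $|t|\le1$, its flow $\Phi_F^t$ is a symplectic diffeomorphism from $\mathcal D(\varrho)$ onto an open subset of $\mathcal D(\varrho+C\theta)$. Moreover,
$$|D\Phi_F^t(u)z|_{\Phi_F^t(u)}\le(1+C\theta)|z|_u,\qquad\|\Phi_F^t(u)-u\|_{E_p}\le C\theta\|u\|_{E_p}.$$

*Proof.* Hamilton's equations are the restriction, to the invariant real graph $J_j=|u_j|^2-\xi_j$, of
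$$\dot u_j=-\mathrm i(\partial_{\bar u_j}F+u_j\partial_{J_j}F),\qquad\dot{\bar u}_j=\mathrm i(\partial_{u_j}F+\bar u_j\partial_{J_j}F),\qquad\dot J_j=\mathrm i\,\Theta_jF .$$
The terms involving $J_j$ are absent for $|j|>N$. Use the complex norm $\sup_{j,k}\{|J_j|/r^2,|\zeta_k|/w_k\}$. By (5) and $w_k\ge r\phi_k$, this field is holomorphic and bounded by $C\theta$ on the ball of radius $3/4$. Its derivative is therefore bounded by $C\theta$ on the ball of radius $1/2$. This gives all assertions except the last.

For the last one, let $\langle j\rangle_R=\min(\langle j\rangle,R)$ and $\|u\|_R=\sup_j\langle j\rangle_R^p|u_j|$. By (3), each monomial $J^m\zeta^\beta$ of $\partial_kF$ contains a factor $\zeta_{k'}$ with $|k|\le|\beta||k'|$. Extract this factor. On $\mathcal D(1/2)$, (6) then gives
$$\langle k\rangle_R^p\,|\partial_kF(u)|\le\sup_{n\ge0}\big((n+1)^p2^{-n}\big)\,|D^2F|_1\,\|u\|_R\le C\theta\|u\|_R .$$
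Also $|\partial_{J_j}F(u)|\le C\theta$. Apply Gronwall's inequality and let $R\to\infty$. $\square$

**Lemma 6 (Lie series).** Let $\eta\ge\gamma/1000$ and $\vartheta'=\vartheta+2\eta\le2$. Let $\chi$ be real with $\|\chi\|^*_{\vartheta'}\le r^{5/2}$. Let $F,U$ be symbols of finite norm $\|\cdot\|_{\vartheta'}$, and let $h$ be a smooth function on $E_\sigma$ such that $U$ represents $\{h,\chi\}$. Then, on $\mathcal D(2/5)$,
$$(h+F)\circ\Phi_\chi^1=h+F+U+R,\qquad\|R\|_\vartheta\lesssim r^{-2}\|\chi\|^*_{\vartheta'}\big(\|F\|_{\vartheta'}+\|U\|_{\vartheta'}\big).$$

*Proof.* Write $\operatorname{ad}=\{\cdot,\chi\}$ and put
$$R=\sum_{n\ge1}\Big(\frac{\operatorname{ad}^nF}{n!}+\frac{\operatorname{ad}^nU}{(n+1)!}\Big).$$
Apply Lemma 2 $n$ times, going from $\vartheta+\eta$ to $\vartheta$ in steps $\eta/n$ and always measuring $\chi$ at $\vartheta'$. Since $n^n\le3^nn!$, we get
$$\|\operatorname{ad}^nF\|_\vartheta/n!\le\big(CN^{C'}r^{-2}\|\chi\|^*_{\vartheta'}\big)^n\|F\|_{\vartheta'},$$
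and likewise for $U$. The ratio is at most $r^{1/4}$, so summing $s$-th powers bounds $R$. The same estimate shows that the remainder in Taylor's formula for $t\mapsto(h+F)\circ\Phi_\chi^t$ tends to zero. $\square$

## 4. The inductive step

### 4.1. The integrable part

We use real quadratic polynomials in the actions,
$$h(I)=\text{const}+\sum_j\mu_jI_j+\tfrac12\sum_{j,j'}B_{jj'}I_jI_{j'},\qquad B=B^T.$$
They are functions of $u$ through $I_j=|u_j|^2$. Put $|B|=\sup_j|B_{j\,\cdot}|_{(1)}$ and $\operatorname{dist}(h,h')=\|\mu-\mu'\|_{\ell^\infty}+|B-B'|$. Let
$$h_0(I)=\sum_j\lambda_jI_j+g\Big(\sum_jI_j\Big)^2-\frac g2\sum_jI_j^2 .$$
Call $h$ *admissible* if $\operatorname{dist}(h,h_0)\le2\varepsilon^{1/10}$. An admissible $h$ satisfies
$$\|\nabla h(I)-\lambda\|_{\ell^\infty}\le3\varepsilon^{1/10}\qquad\text{whenever }0\le I_j\le a_j^2\text{ for all }j. \tag{7}$$
By the definition of $|B|$, every finitely supported $\nu$, with $\Sigma=\sum_j\nu_j$, satisfies the twist estimate
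$$\big|(B\nu)_j-g(2\Sigma-\nu_j)\big|\le\frac{|g|}{10}\max\big(|\Sigma|,\|\nu\|_{\ell^\infty}\big). \tag{8}$$

Let $Y_j=J_j$ for $|j|\le N$, and $Y_j=u_j\bar u_j$ otherwise. Then $h=h(\xi)+\nabla h(\xi)\cdot Y+h^{(2)}$, where
$$h^{(2)}=\tfrac12\sum B_{jj'}Y_jY_{j'},\qquad\|h^{(2)}\|_2\lesssim r^4. \tag{9}$$
To check the bound, note that $h^{(2)}$ is a single block. The terms $|\cdot|$ and $|\cdot|_\nabla$ are bounded directly by (2). Each matrix in $D^dh^{(2)}$, $2\le d\le4$, consists of boundedly many bounded entries, plus possibly a form of type $0$ given by a row of $B$ with the entries $|j|\le N$ deleted. Its weak norm is thus at most $CN$. By (2), the monomials of $D^dh^{(2)}$ have total weight at most $C(Nr)^{4-d}$.

We also record the absence of four-wave resonances. If $\nu\ne0$ satisfies (3) and $\|\nu\|_{\ell^1}\le5$, then $\nu=e_{j_1}+e_{j_2}-e_{j_3}-e_{j_4}$ with $j_1\ne j_3,j_4$. Therefore $|\sum j^2\nu_j|=2|j_1-j_3||j_1-j_4|\ge2$, and
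$$|\lambda\cdot\nu|\ge2-4\|V\|_{\ell^\infty}>0. \tag{10}$$

### 4.2. Revealing the actions

From now on, $I$ is the random sequence in the Theorem. Let $r_0=\varepsilon$ and $r_{n+1}=r_n^{51/50}$, with associated $q_n,N_n,\gamma_n$.

For $|j|\le N_n$, bisect $[a_j^2/2,a_j^2]$ repeatedly, stopping as soon as the cells have length at most $r_n^2/4$. Let $\xi^n_j$ be the left endpoint of the cell containing $I_j$. Put $\xi_j^n=0$ for $|j|>N_n$.

The centre $\xi^n$ takes finitely many values and determines all earlier centres. Conditionally on $\xi^n$, the $I_j$ are independent, and $I_j$ is uniform on an interval of length at least
$$\min(a_j^2/2,\ r_n^2/8). \tag{11}$$
Moreover,
$$|I_j-\xi^n_j|,\ |\xi_j^{n+1}-\xi_j^n|\le r_n^2/4\quad(|j|\le N_n),\qquad\|I-\xi^n\|_{\ell^1}\lesssim r_n^2. \tag{12}$$

Fix a step. Write $r,\xi$ for the current scale and centre, and mark objects at the next scale by $+$. Then
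$$r_+=rq^{100},\qquad N_+\le N^2,\qquad\phi_j\le\phi_j^+\le q^{-1}\phi_j .$$

**Proposition 7.** Condition on $\xi$. Fix an admissible $h$ and a real symbol $P$ with
$$\|P\|_{1+\gamma}\le r^5,\qquad\|P^{\rm int}\|_{1+\gamma}\le r^{11/2}. \tag{13}$$
For a set of $\xi^+$ of conditional probability at least $1-q^{1/2}$, there are a real quadratic polynomial $h_+$ and real symbols $\chi,P_+$ at the next scale, determined by $h,P,\xi^+$, such that:

- $[\chi]^+_1\le r_+^{5/2}$, and $(h+P)\circ\Phi^1_\chi=h_++P_+$ on $\mathcal D_+(2/5)$;
- $P_+$ satisfies (13) at the next scale;
- $\operatorname{dist}(h_+,h)\le r^{1/10}$ and $\|\nabla h_+(I)-\nabla h(I)\|_{\ell^\infty}\le qr^2$.

*Proof.* Put $\eta=(\gamma-\gamma_+)/4=\gamma/204$ and $\vartheta_i=1+\gamma-i\eta$, so that $\vartheta_4=1+\gamma_+$. Norms are taken at $\vartheta_0$ unless indicated. The two bounds we must reach are
$$r_+^5=q^{500}r^5,\qquad r_+^{11/2}=q^{550}r^{11/2}.$$

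**Step 1: change of scale.** Call a mode $j$ *active* if $a_j\ge rq^{98}$, and *passive* otherwise. By (2), all modes $|j|>N$ are passive. With $\kappa=q^{97}$,
$$w_j^+\le w_j\ \text{ for all }j,\qquad w_j^+\le\kappa w_j\ \text{ for passive }j. \tag{14}$$
Indeed, for passive $|j|\le N$ we have $w_j^+\le5rq^{98}$ and $w_j\ge r$. For $|j|>N$ we have $w_j^+\le(4r+q^{99})r\phi_j$. The active case is immediate.

The substitution
$$J_j=J_j^++\xi_j^+-\xi_j\qquad(|j|\le N) \tag{15}$$
turns a symbol into one at the next scale that represents the same function. It does not change the exponents $\alpha$. By (12) and (14), it does not increase the majorants $|\cdot|_\vartheta$ for $1\le\vartheta\le2$.

Suppose that every monomial of $F$ has exactly $n$ passive $\zeta$-factors, counted with multiplicity. Then each monomial of $D^dF$ has at least $n-d$ of them. Since $\rho_d^+\le\kappa^d\rho_d$, we get $[F^\ell]^+\le\kappa^n[F^\ell]$.

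Each old block $F^\ell$ splits into at most $(CN_+)^n$ new blocks. By Lemma 3, each of these has norm at most $CN_+[F^\ell]^+$. Since $(CN_+)^{1/s}\le q^{-1}$, we conclude, uniformly in $n$, that
$$\|F\|^+\lesssim q^{96n}\|F\|. \tag{16}$$

**Step 2: negligible terms.** Let $M=N^{301}$. Assign each monomial of $P-P^{\rm int}$ to the first class that applies:

- $P_{\rm pas}$: it has at least six passive $\zeta$-factors;
- $P_{\rm deg}$: it has $|\alpha|>N$;
- $P_{\rm far}$: it has at least four factors $\zeta_k$ with $|k|>M$;
- $P_{\rm main}$: all remaining monomials.

By Lemma 3, each class has norm $\lesssim r^5$. So does its part with any given number of passive factors. Summing (16) over $n\ge6$ gives
$$\|P_{\rm pas}\|^+\lesssim q^{576}r^5.$$
Using (16) for $n\le5$ and decreasing $\vartheta$ gives
$$\|P_{\rm deg}\|^+_{\vartheta_1}\lesssim(\vartheta_1/\vartheta_0)^{N-4}r^5\le q^{576}r^5.$$

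Now let $F$ be a block of $P_{\rm far}$. For $d\le3$, each monomial of $D^dF$ has a factor with $|k|>M$. By (6), (2) and $(N/M)^\sigma=r^3$,
$$|D^dF|\le\Big(2\sum_{|k|>M}w_k\Big)|D^{d+1}F|\lesssim r^4|D^{d+1}F| .$$
It remains to bound $|F|_\nabla$. If $|k|\le N^2$, then $\phi_k^{-1}\le N^\sigma$. If $|k|>N^2$, then (3) and $|\alpha|\le N$ show that each monomial of $\partial_kF$ has a factor with $|k'|\ge|k|/N$. For that factor, $2w_{k'}\le4rN^\sigma\phi_k$. So, by (6),
$$|F|_\nabla\le N^\sigma\big(|D^1F|+4r|D^2F|\big)\lesssim r^8|D^4F|.$$
It follows that
$$[F]^+\lesssim(r^7+r_+^{21/4})|D^4F|\lesssim q^{525}[F].$$
There are at most five passive factors, so splitting into new blocks costs a factor $\lesssim1$. Altogether,
$$\|P_{\rm pas}+P_{\rm deg}+P_{\rm far}\|^+_{\vartheta_1}\lesssim q^{525}r^5. \tag{17}$$

**Step 3: resonant terms.** Put
$$\omega=\nabla h(\xi^+),\qquad\delta=r^2q^{198}=r_+^2q^{-2}.$$
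Let $\mathcal N_\ell$ be the set of vectors $\nu$ occurring in the old block $P^\ell_{\rm main}$. Call $\ell$ *bad* if $|\omega\cdot\nu|<\delta$ for some $\nu\in\mathcal N_\ell$. We claim that, uniformly in $\ell$,
$$\mathbb P(\ell\text{ is bad}\mid\xi)\lesssim q^2. \tag{18}$$

We first count the relevant $\nu$. Since $\|\nu\|_{\ell^1}\le N$ and $|\omega_j-j^2|\le1$, only those with $|\sum j^2\nu_j|\le2N$ matter. Let $\nu'$ be the restriction of such a $\nu$ to $|j|>M$. Then $\|\nu'\|_{\ell^1}\le3$, and the sums $S_1=\sum j\nu_j'$, $S_2=\sum j^2\nu'_j$ satisfy
$$|S_1|\le NM,\qquad|S_2|\le3NM^2.$$
Up to the sign of $\nu$, there are three cases.

- All entries of $\nu'$ are nonnegative. Then $S_2$ bounds its support.
- $\nu'=e_{j_1}-e_{j_2}$ with $j_1\ne j_2$. Then $j_1-j_2=S_1$ and $|j_1+j_2|\le|S_2|$.
- $\nu'=e_{j_1}+e_{j_2}-e_{j_3}$ with $j_3\ne j_1,j_2$. Then $2(j_1-j_3)(j_2-j_3)=S_1^2-S_2$. This bounds both differences, and $S_1$ then bounds $j_3$.

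In every case, $\nu$ is supported in $|j|\le CN^2M^2$. It equals $\ell$ on $|j|\le N$, and $\sum_{|j|>N}|\nu_j|\le5$. So the number of relevant $\nu\in\mathcal N_\ell$ is at most $(CN^2M^2)^5\lesssim1$.

Fix one of them. If $\nu$ vanishes on all active modes, then $\|\nu\|_{\ell^1}\le5$. In that case (7) and (10) give $|\omega\cdot\nu|>\delta$.

Otherwise, choose an active $j$ maximizing $|\nu_j|$ among the active modes. Then $\|\nu\|_{\ell^\infty}\le5|\nu_j|$, so (8), with $\Sigma=0$, gives $|(B\nu)_j|\ge|g|/2$. By (12),
$$|\nu\cdot(\nabla h(I)-\omega)|\lesssim r_+^2=q^2\delta .$$
Hence $|\omega\cdot\nu|<\delta$ implies $|\nu\cdot\nabla h(I)|<2\delta$. The function $\nu\cdot\nabla h(I)$ is affine in $I_j$ with slope $(B\nu)_j$. With the other actions fixed, this confines $I_j$ to an interval of length at most $8\delta/|g|$. By (11), $I_j$ is uniform on an interval of length at least $r^2q^{196}/2$. The probability is thus at most $Cq^2$, which proves (18).

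The old-scale numbers $[P^\ell_{\rm main}]$ do not depend on $\xi^+$. Therefore
$$\mathbb E\Big(\sum_{\ell\text{ bad}}[P_{\rm main}^\ell]^s\ \Big|\ \xi\Big)\lesssim q^2\|P_{\rm main}\|^s.$$
By Markov's inequality, the sum is at most $q\|P_{\rm main}\|^s$ with conditional probability at least $1-q^{1/2}$. Fix such a $\xi^+$.

Write $P_{\rm main}=P_{\rm res}+G$, where $P_{\rm res}$ is the sum of the bad blocks. Since $1/s=600$, (16) gives
$$\|P_{\rm res}\|^+\lesssim q^{600}r^5,\qquad\|G\|^+\lesssim r^5. \tag{19}$$
Every monomial of $G$ has $|\omega\cdot\nu|\ge\delta$. All our selection rules are symmetric under $u\leftrightarrow\bar u$, so all the pieces are real.

**Step 4: integrable terms.** The symbol $P^{\rm int}$ is a series in $J$ and the products $u_j\bar u_j$. Apply (15), and also substitute $u_j\bar u_j=\xi_j^++J_j^+$ for $|j|\le N_+$. We obtain a symbol $Q=\sum_{n\ge0}Q_n$ representing the same function, with $Q_n$ homogeneous of degree $n$ in $Y^+$. We claim that, uniformly in $n$,
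$$[Q_n]^+\lesssim\kappa^{2n}r^{11/2}. \tag{20}$$

The series $D^dQ$ is obtained from $D^dP^{\rm int}$ by deleting the entries having an index $|k|\le N_+$, and then substituting. The deletion costs a factor at most $CN_+$.

The substitution does not increase majorants, even if we use the enlarged radius $\vartheta_0r_+^2/\kappa^2\le2r^2q^6$ for $J^+$, and the enlarged radius $\vartheta_0w_k^+/\kappa$ for $\zeta_k$, $|k|>N_+$. This follows from (14) and the inequalities
$$|\xi_j^+-\xi_j|+2r^2q^6\le r^2\qquad(|j|\le N),$$
$$\xi_j^++2r^2q^6\le(4a_j+rq)^2\le w_j^2\qquad(|j|\le N_+).$$
Returning to the true radii gains a factor $\kappa^{2n-d}$ in the derivatives of order $d$ of $Q_n$. Since $\rho_d^+\le\kappa^d\rho_d$ and $\phi^+\ge\phi$, (20) follows. In particular, as $Q$ is a single block,
$$\Big\|\sum_{n\ge3}Q_n\Big\|^+\lesssim q^{582}r^{11/2}. \tag{21}$$

Define $h_+=h+Q_0+Q_1+Q_2$, reading $Y^+$ as the actions minus $\xi^+$. Write $Q_1=\sum\Delta_jY_j^+$ and $Q_2=\frac12\sum\tilde B_{jj'}Y_j^+Y_{j'}^+$. Then $\|\Delta\|_{\ell^\infty}\le r_+^{-2}[Q_1]^+\le r^3$. The rows of $\tilde B$ are controlled as follows.

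- If $|j|\le N_+$, the part $|j'|>N_+$ of row $j$ is the coefficient of $J_j^+$ in $D^2Q_2$.
- If $|j|>N_+$, that part is the sequence in $D^4Q_2$ with $k_3=(j,+)$ and $k_4=(j,-)$, except that the entry $j'=j$ is doubled there.
- Each of the at most $CN_+$ remaining entries is bounded by $Cr_+^{-4}[Q_2]^+$. This follows from the scalar majorant of $Q_2$ if $|j|\le N_+$, and from symmetry otherwise.

Hence
$$|\tilde B|\lesssim r_+^{-21/4}r^{11/2}=q^{725}.$$
We have $\mu_+-\mu=\Delta-\tilde B\xi^+$ and $\nabla h_+(I)-\nabla h(I)=\Delta+\tilde B(I-\xi^+)$. Since $r^{1/10}=q^{500}$, both assertions about $h_+$ follow, the second by (12).

**Step 5: the change of variables.** All norms are now at the new scale. Expand $h$ at $\xi^+$ as in (9). Put $G_0=G$ and, for $0\le i<300$,
$$\chi^{(i)}=-L_\omega^{-1}G_i,\qquad G_{i+1}=\{h^{(2)},\chi^{(i)}\}.$$
A bracket with $h^{(2)}$ does not change $\nu$, so Lemma 4 applies at each stage. The sum $\chi=\sum_i\chi^{(i)}$ satisfies
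$$\{h,\chi\}=G_{300}-G.$$

Decrease $\vartheta$ from $\vartheta_1$ to $\vartheta_2$ in 300 equal steps. By (9) and Lemmas 2 and 4, each stage multiplies the bound for $G_i$ by a factor $\lesssim r_+^2/\delta=q^2$. Thus
$$\|\chi\|^*_{\vartheta_2}\lesssim r^5/\delta=r^3q^{-198},\qquad\|G_{300}\|_{\vartheta_2}\lesssim q^{600}r^5 .$$
In particular, $\|\chi\|^*_{\vartheta_2}\le r_+^{5/2}$.

The function $P$ is represented by $Q+P_{\rm pas}+P_{\rm deg}+P_{\rm far}+P_{\rm res}+G$, whose norm at $\vartheta_2$ is $\lesssim r^5$. Lemma 6 gives $(h+P)\circ\Phi_\chi^1=h_++P_+$, where
$$P_+=\sum_{n\ge3}Q_n+P_{\rm pas}+P_{\rm deg}+P_{\rm far}+P_{\rm res}+G_{300}+R,$$
$$\|R\|_{\vartheta_4}\lesssim r_+^{-2}\cdot r^3q^{-198}\cdot r^5=q^{2102}r^{11/2}.$$
By (17), (19) and (21), $\|P_+\|_{\vartheta_4}\lesssim q^{525}r^5$.

Only $\sum_{n\ge3}Q_n$ and $R$ contain monomials with $\nu=0$. By (21) and Lemma 3, $\|P_+^{\rm int}\|_{\vartheta_4}\lesssim q^{582}r^{11/2}$.

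Since $525>500$ and $582>550$, (13) holds at the new scale. $\square$

## 5. Proof of the Theorem

### 5.1. The first step

Work at the scale $r=\varepsilon$, where $w_j\le5r\phi_j$ for all $j$. The Hamiltonian of (1) is
$$H=\sum_j\lambda_j|u_j|^2+\sum_{n\ge2}c_nK_n,\qquad K_n=\frac1{2\pi}\int|u|^{2n}dx=\sum_\alpha\frac{(n!)^2}{\alpha!}\zeta^\alpha .$$
Here $c_2=g/2$, $|c_n|\le C^n$, and the last sum is over the $\alpha$ of degree $2n$ satisfying (3).

The coefficient of $\zeta^\beta$ in any derivative of $K_n$ is $(n!)^2/\beta!$ whenever the degree and (3) allow it. So all the sequences $A$ of §2.3 are constant. With $W=2\sum_kw_k\le CNr$, we get
$$|D^dK_n|_2\le(2n)^dW^{2n-d}\qquad(0\le d\le4).$$
Each monomial of $\partial_kK_n$ has a factor with $|k'|\ge|k|/(2n)$. By (6), $|K_n|_\nabla\le10r(2n)^\sigma|D^2K_n|$. Hence $[K_n]_2\le(CNr)^{2n}$. There are at most $(CN)^{2n}$ blocks, so Lemma 3 gives
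$$\|K_n\|_2\le(CN^{C'}r)^{2n}.$$

We have $\sum\lambda_j|u_j|^2+c_2K_2^{\rm int}=h_0$. By (10) and Lemmas 3 and 4, the symbol
$$\chi_0=-c_2L_\lambda^{-1}(K_2-K_2^{\rm int})$$
satisfies $\|\chi_0\|_2^*\lesssim r^4$. Apply Lemma 6 with $h=\sum\lambda_j|u_j|^2$ and $F=\sum c_nK_n$. It gives
$$H\circ\Phi^1_{\chi_0}=h_0+P_0,\qquad\|P_0\|_{3/2}\lesssim r^6 .$$
By Lemma 3, $P_0$ satisfies (13).

### 5.2. Iteration and convergence

Apply Proposition 7 repeatedly. The objects $h_n,P_n,\chi_n$ depend only on $\xi^n$, as its conditioning requires. Each $h_n$ is admissible, because $\sum r_n^{1/10}\le2\varepsilon^{1/10}$. The probability that some step fails is at most
$$\sum_nq_n^{1/2}\le2\varepsilon^{1/10000}.$$
Fix $I$ for which no step fails.

The frequencies $\omega^n=\nabla h_n(I)$ converge to some $\omega$, and
$$\|\omega-\omega^n\|_{\ell^\infty}\le2q_nr_n^2. \tag{22}$$
Taking $n=0$ gives $\|\omega-\lambda\|_{\ell^\infty}\le C\varepsilon^2\le\varepsilon$.

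Let $\mathcal D_n$ be the set $\mathcal D(1/3+\gamma_n)$ at scale $r_n$ and centre $\xi^n$. It contains $T_I$. By Lemma 5, (12) and (14), the closure of $\Phi^t_{\chi_{n+1}}(\mathcal D_{n+1})$ lies in $\mathcal D_n$ for $|t|\le1$. So the maps
$$\Psi_{m,n}=\Phi^1_{\chi_m}\circ\cdots\circ\Phi^1_{\chi_n}$$
are defined, symplectic and injective on $\mathcal D_n$, and $H\circ\Psi_{0,n}=h_n+P_n$ there.

Write $|z|_{u,n}$ for the tangent norm at scale $r_n$. These norms increase with $n$ and dominate $\|z\|_{E_\sigma}$. Since $\prod(1+Cr_n^{1/2})\le2$, Lemma 5 gives
$$\|D\Psi_{m,n}(u)z\|_{E_\sigma}\le2|z|_{u,n}. \tag{23}$$
Integrating along the flow of $\chi_{n+1}$, we get $\|\Psi_{m,n+1}-\Psi_{m,n}\|_{E_\sigma}\le Cr_{n+1}^{1/2}$ on $T_I$. Thus $\Psi_{m,n}$ converges uniformly on $T_I$ to a map $\Psi_{m,\infty}$. The last estimate of Lemma 5 gives
$$\|\Psi_{m,\infty}(v)-v\|_{E_p}\le C\varepsilon r_m^{1/2}. \tag{24}$$

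Put $\Psi=\Psi_{0,\infty}$. Then (24) completes the proof of assertion 2.

Since $p>\sigma$, the product topology on $T_I$ is the $E_\sigma$ topology. So $\Psi$ is continuous into $E_\sigma$. Being bounded in $E_p$, it is continuous into $E_{p'}$ for every $p'<p$.

Suppose $\Psi(v)=\Psi(v')$. Since $\Psi=\Psi_{0,m}\circ\Psi_{m+1,\infty}$ and $\Psi_{0,m}$ is injective, we have $\Psi_{m+1,\infty}(v)=\Psi_{m+1,\infty}(v')$ for all $m$. By (24), $v=v'$. Hence $\Psi$ is injective.

### 5.3. Invariance

Let $v\in T_I$. Since $p>\sigma+2$, the curve $v^n(t)=(e^{-\mathrm i\omega_j^nt}v_j)_j$ is $C^1$ in $E_\sigma$. It solves Hamilton's equations for $h_n$. The map $\Psi_{0,n}$ is symplectic with invertible differential, so $u^n=\Psi_{0,n}(v^n)$ satisfies
$$\dot u^n=X_H(u^n)-D\Psi_{0,n}(v^n)\,X_{P_n}(v^n).$$
By (13), (23) and Lemma 5, the last term is $O(r_n^3)$ in $E_\sigma$.

The curves $u^n(t)$ converge in $E_\sigma$ to $\Psi\big((e^{-\mathrm i\omega_jt}v_j)_j\big)$, locally uniformly in $t$. The field $X_H$ is continuous from a neighbourhood of $0$ in $E_\sigma$ to $E_{\sigma-2}$. Passing to the limit in the integrated equation proves assertion 1.

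### 5.4. Rational independence

Fix an integer vector $\nu\ne0$ with finite support contained in $\{j:a_j>0\}$. We may assume that $\Sigma=\sum\nu_j\ge0$. There is a $j$ in the support of $\nu$ with
$$|2\Sigma-\nu_j|\ge\tfrac13\max(\Sigma,\|\nu\|_{\ell^\infty}).$$
Indeed, if $\|\nu\|_{\ell^\infty}\ge3\Sigma$, take $j$ maximizing $|\nu_j|$. Otherwise $\Sigma>0$, and we take a $j$ in the support with $\nu_j\le\Sigma$. By (8), $|(B\nu)_j|\ge|g|/5$ for every admissible $h$.

If no step fails and $\omega\cdot\nu=0$, then (22) gives
$$|\nu\cdot\nabla h_n(I)|\le2\|\nu\|_{\ell^1}q_nr_n^2\qquad\text{for every }n.$$
Condition on a value of $\xi^n$ for which the first $n$ steps succeed, and vary $I_j$. By (11), this inequality has conditional probability at most
$$\frac{C\|\nu\|_{\ell^1}\,q_nr_n^2}{\min(a_j^2,r_n^2)},$$
which tends to $0$ as $n\to\infty$. So the event $\omega\cdot\nu=0$ has probability zero. There are countably many $\nu$, and removing these null sets proves assertion 3. $\blacksquare$
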